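# The approximability of TSP with segments and convex regions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the traveling salesman problem with neighborhoods, we are given $n$ regions in the plane and look for a shortest closed curve that meets all of them. We study convex regions that may have any size and may overlap. Even for line segments, the best known guarantee is the $O(\log n)$ of Mata and Mitchell (1995), and it has been open whether a constant factor is possible.

We give an $O(\log\log n)$-approximation for segments and an $O(\sqrt{\log n\log\log n})$-approximation for arbitrary convex polygons. Both build on an idea from the QPTAS for stabbing rectangles of Eisenbrand et al. (2021). We then answer the constant-factor question in the negative. No constant factor is possible for convex polygons unless P = NP. Under the Small Set Expansion Hypothesis, the same holds for segments.

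## 1 Introduction

The *traveling salesman problem with neighborhoods* (TSPN) asks for a shortest closed curve, called a tour, that meets each of $n$ given regions in the plane. It was introduced by Arkin and Hassin [2]. When the regions are points, it has a polynomial time approximation scheme (PTAS) [3, 18].

For connected polygonal regions, Mata and Mitchell [17] gave an $O(\log n)$-approximation. Constant factors are known for connected regions that have comparable diameters [9] or are pairwise disjoint [20], and for arbitrary disks [10]. Dumitrescu and Tóth [10] point out how little is known about which classes of regions admit a constant factor. The question has remained open for convex regions, and even for segments of arbitrary lengths and directions. For both classes, the state of the art is the $O(\log n)$-approximation, together with the APX-hardness proved by Elbassioni, Fishkin and Sitters [12].

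### Our contribution

We prove the following.

i) TSPN has an $O(\log\log n)$-approximation for segments, and for convex polygons with a bounded number of vertices. If the edges use a bounded number of directions, as for axis-parallel rectangles, the ratio is constant.

ii) TSPN has an $O(\sqrt{\log n\log\log n})$-approximation for arbitrary convex polygons.

iii) For convex polygons, approximating TSPN within any constant factor is NP-hard. Assuming the Small Set Expansion Hypothesis (SSEH), this holds already for segments.

Result iii) settles the constant-factor question for convex regions, and settles it conditionally for segments. We do not know whether SSEH can be replaced by P ≠ NP, or whether the ratios in i) and ii) are tight.

### Related work

Approximation schemes are known for disjoint fat regions [19], for unit disks and unit squares [4], and for parallel segments of similar length [14]. For connected regions that need not be convex, Safra and Schwartz [23] showed that a factor below 2 is NP-hard.

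Our starting point is the QPTAS of Eisenbrand, Gallato, Svensson and Venzin [11] for stabbing rectangles by horizontal segments. At each of $O(\log n)$ scales, their algorithm adds cuts worth about a $1/\log n$ fraction of the optimum. It removes the objects that these cuts hit, and the surviving objects interact only locally. We use this scheme with cuts placed around a short network. Our lower bounds also go through a stabbing problem, but need other ideas.

The reduction of TSPN to a hitting set problem on quadtree cells follows [20, 10]. Splitting an object according to an LP solution goes back at least to [13]. Lemma 2.2 is the classical approximation of convex bodies [8], and Lemma 3.2 is an elementary case of Jones's traveling salesman theorem [15]. Encoding vertex cover by short detours is standard in hardness proofs for TSPN [5, 12, 23]. The recursion in Section 5 was suggested by the nested tree hypergraphs of [21, 1].

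### Notation and preliminaries

An instance consists of $n$ convex polygons with rational vertices, called *regions*. Segments and points are allowed, and are their own boundary. We write $\mathrm{OPT}$ for the length of a shortest tour and $|\cdot|$ for length. A square $Q$ has side $s(Q)$, and $7Q$ is the concentric square of side $7s(Q)$.

Our algorithms build a connected union of segments that meets every region. Traversing it twice gives a tour. We state them for the real RAM and assume that $n$ exceeds a suitable constant.

A linear program finds a smallest axis-parallel square meeting all regions. If this is a point, we are done. Otherwise we scale it to $[0,1]^2$. Every tour then has $\ell_\infty$-diameter at least 1, so $\mathrm{OPT}\ge1$. We add the boundary of the square to our solution. The regions it misses lie in the interior of the square.

For each such region $R$, fix a point $p_R\in R$ and let $d_R$ be its diameter. Scan these regions by increasing diameter, and select $R$ if $|p_R-p_S|>4d_R$ for all previously selected $S$. For the selected regions, the disks of center $p_R$ and radius $2d_R$ are disjoint. If there are at least two, an optimal tour has length at least $d_R$ in each of them. Hence $\sum d_R\le\mathrm{OPT}$, and a minimum spanning tree of the selected points has length $O(\mathrm{OPT})$.

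Let $G$ be this tree, joined to the boundary of the square. Then $|G|=O(\mathrm{OPT})$ and $|G|=O(n)$, and every region $R$ inside the square satisfies
$$\operatorname{dist}(p_R,G)\le4d_R.\tag{1}$$
We add $G$ to the solution. At total cost at most 1, we also connect to $G$ every region within distance $1/n$ of it. The remaining regions are called *far*.

A *cell* is a maximal half-open dyadic square $Q\subseteq[0,1]^2$ with $\operatorname{dist}(Q,G)\ge50s(Q)$. The cells partition $[0,1]^2\setminus G$. By maximality,
$$50s(Q)\le\operatorname{dist}(p,G)\le103s(Q)\qquad\text{for all }p\in Q.\tag{2}$$
We keep only the $O(n^2)$ cells of side at least $1/(103n)$. They cover all far regions.

To *buy* $Q$ means to add the boundary of $7Q$ and a shortest segment joining it to $G$. This costs $O(s(Q))$ and reaches every far region $R$ that meets $7Q$. Indeed, $R\subseteq7Q$ would give $\operatorname{dist}(p_R,G)>45s(Q)>4d_R$, contradicting (1).

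We will round the linear program
$$\min\sum_Qs(Q)x_Q\quad\text{subject to}\quad\sum_{Q\cap\partial R\ne\emptyset}x_Q\ge1\ \text{ for all far }R,\qquad x\ge0.\tag{LP}$$

**Lemma 1.1.** *The value of (LP) is $O(\mathrm{OPT})$.*

*Proof.* An optimal tour $T$ does not fit inside a far region $R$, so it meets $\partial R$. The cells met by $T$ therefore form a feasible solution. For each such cell $Q$, the tour leaves the concentric square of side $3s(Q)$, so it has length at least $s(Q)$ in that square. By (2), every point lies in $O(1)$ of these enlarged squares. ∎

## 2 An $O(\log\log n)$-approximation for segments

In this section we treat segments and polygons with few vertices. Lemmas 2.1 and 2.3 are stated in a form that also serves for general convex regions.

The obstacle to rounding (LP) is a segment that runs close to $G$ for a long time, since it meets many small cells. We first hit all such segments by cheap cuts at every scale. Each surviving segment then moves away from $G$ at a definite rate as we leave its endpoints. It meets only polylogarithmically many cells, and random sampling suffices.

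Let $\gamma:[0,L]\to G$ be a closed walk at unit speed that covers $G$, with $L\le2|G|$. An *arc* is the image of a dyadic subinterval of $[0,L]$ of length $d=L2^{-j}\ge1/n$. The arcs form $H=O(\log n)$ levels, and the values $d$ on each level sum to $L$.

A finite subset $W$ of an arc $\alpha$ is a *witness set with error* $\varepsilon\le d$ if, for all unit vectors $u$,
$$\max_{w\in W}\langle u,w\rangle\ge\max_{p\in\alpha}\langle u,p\rangle-\varepsilon .$$
Fix a parameter $\eta\le1/2$. To *cut* at $\alpha$, we add for each $w\in W$ the boundary of the square with center $w$ and half-side $\varepsilon+4\eta d$, joined to $w$. This costs $O(|W|(\varepsilon+\eta d))$.

A polygonal path is *$\eta$-straight* if the directions of any two of its edges differ by at most $\eta$.

**Lemma 2.1** (Cutting at every scale). *Suppose we cut at every arc. Let $c$ be an $\eta$-straight path in a far region that the cuts miss. If $p\in c$ has distance at least $r$ along $c$ from both ends, then $\operatorname{dist}(p,G)\ge\eta r/20$.*

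*Proof.* Choose $d=L2^{-j}$ with $d\le r/10<2d$, and suppose that $\operatorname{dist}(p,G)<\eta d$. The region is far, so $d>1/n$. Hence some arc $\alpha$ of length $d$ passes within $\eta d$ of $p$.

Take coordinates with origin $p$ and with the $x$-axis along an edge of $c$ through $p$. Over $[-8d,8d]$, the path $c$ is the graph of a function $g$ with $|g(x)|\le2\eta|x|$. The arc $\alpha$ is connected, lies within $1.5d$ of $p$, and avoids $c$. So it lies on one side of the graph, say below.

Some witness $w$ of $\alpha$ has height at least $-\eta d-\varepsilon$. Above $w$, the graph has height at most $3\eta d$. Thus $c$ meets the square around $w$. This square has diameter less than $10d$, so $c$ also meets its boundary, a contradiction. ∎

**Lemma 2.2** (Few witnesses). *For every integer $k\ge4$, an arc of length $d$ has a witness set of at most $3k$ points with error $4\pi d/k^2$.*

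*Proof.* The convex hull of the arc has perimeter at most $2d$. Choose an extreme vertex for each of $k$ evenly spaced directions. Also mark $k$ evenly spaced points on the boundary of the hull, and for each choose both ends of an edge containing it.

Let $v$ be an extreme vertex for a direction $u$. Let $w$ be the last chosen vertex at or before $v$ along the boundary. The boundary path from $w$ to $v$ has length at most $2d/k$, and its outer normals are within angle $2\pi/k$ of $u$. Hence $\langle u,v-w\rangle\le4\pi d/k^2$. ∎

We now show how to reach the regions that survive the cuts.

**Lemma 2.3** (Rounding). *Let $\tau=10^{-5}\eta$. Suppose we cut at every arc, and the boundary of each far region is given as a union of at most $m$ paths that are $\tau$-straight. In time polynomial in the input size, $m$ and $1/\eta$, we can reach all remaining regions at cost*
$$O\big(m\log(m\eta^{-1}\log n)\big)\cdot\mathrm{OPT}.$$

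*Proof.* Let $x$ be an optimal solution to (LP), and let $R$ be a remaining region. Split each of its paths at the midpoint. One of the halves, $c_R$, meets cells of total $x$-value at least $1/(2m)$. For $p\in c_R$, let $r(p)$ be the distance along $c_R$ to the end that is not the midpoint. Lemma 2.1 and (2) give
$$r(p)\le2060\,s(Q)/\eta\qquad\text{for }p\in c_R\cap Q.\tag{3}$$

By (3), the part of $c_R$ with $\rho\le r(p)\le2\rho$ lies in cells of side $\Omega(\eta\rho)$, so it meets $O(1/\eta)$ cells. The part with $r(p)\le1/n$ meets $O(1)$ cells. In total, $c_R$ meets at most $J=O(\eta^{-1}\log n)$ cells.

Call a cell *heavy* if $x_Q\ge1/(4mJ)$. The heavy cells on $c_R$ have total value at least $1/(4m)$. Let $V_R$ be a smallest one, and split $c_R$ at a point of $V_R$. One of the two parts meets heavy cells of total value at least $1/(8m)$. We orient this part away from the splitting point and call it the *branch* of $R$.

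The *type* of a branch consists of the cell $V_R$ and the multiple of $\tau$ closest to the direction of its first edge. For each type, choose as *representative* a branch whose last point is least far in that direction.

We claim that if the representative $b_0$ meets a heavy cell $Q$, then every branch $b$ of the same type meets $7Q$. Let $V$ be the cell of the type, so that $s(V)\le s(Q)$. Let $a_0,a\in V$ be the starting points of $b_0$ and $b$, and let $p\in b_0\cap Q$. Take the direction of the type as the horizontal axis. Both branches are then graphs with slopes at most $3\tau$ in absolute value. There are two cases.

- If $p$ is not to the right of $a$, then $|p-a|\le3s(V)$.
- Otherwise, by the choice of $b_0$, the branch $b$ has a point vertically above or below $p$. By (3), the length $\rho$ of $b_0$ between $a_0$ and $p$ is at most $2060s(Q)/\eta$. The vertical distance is therefore at most $1.5s(V)+6\tau\rho\le2s(Q)$.

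In both cases $b$ meets $7Q$, which proves the claim.

Put $Z=4mJ\lceil2\pi/\tau+1\rceil$. Buy each heavy cell $Q$ independently with probability $\min(1,8m\ln Z\cdot x_Q)$. Then, for each type whose representative meets no sampled cell, buy the cell $V$ of that type. By the claim, all remaining regions are reached.

A representative is missed with probability at most $1/Z$. Each heavy cell $V$ belongs to at most $\lceil2\pi/\tau+1\rceil$ types. So the second step buys cells of expected total side at most
$$\sum_{V\text{ heavy}}\frac{s(V)}{4mJ}\le\sum_Vs(V)x_V .$$
Lemma 1.1 now bounds the expected cost of both steps. The method of conditional expectations makes the choice deterministic. ∎

Take $k=\lceil\log n\rceil$ in Lemma 2.2, and set $\eta=1/k^2$. The cuts on one level cost $O(L/\log n)$, so all cuts together cost $O(\mathrm{OPT})$. Applying Lemma 2.3 with the edges as paths gives the following.

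**Theorem 2.4.** *TSPN with segments has a polynomial time $O(\log\log n)$-approximation. For convex polygons with at most $q\le\log n$ vertices, the ratio is $O(q\log\log n)$.*

With few directions, no cuts are needed. We use a theorem of Chan, Grant, Könemann and Sharpe [6]. Suppose that in a weighted hitting set instance, any $N$ elements induce at most $N\cdot j^{O(1)}$ distinct traces of size at most $j$. Then the LP can be rounded in randomized polynomial time with constant loss.

**Proposition 2.5.** *If all edges are parallel to one of $k$ directions, TSPN with convex polygons has a randomized polynomial time $O(k^2)$-approximation.*

*Proof.* Each far region has an edge meeting cells of total value at least $1/(2k)$. Consider the chosen edges of one direction, and any $N$ cells. Sweep a line of this direction across the plane. Every trace is a run of consecutive cells on the sweep line. Each of the $2N$ insertions and deletions creates $O(j^2)$ new runs of size at most $j$. So the theorem of [6] applies to the fractional solution $2kx$. We repeat this for each direction. ∎

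## 3 A sublogarithmic approximation for convex regions

We now allow any number of vertices.

**Theorem 3.1.** *TSPN with convex polygons has a polynomial time $O(\sqrt{\log n\log\log n})$-approximation.*

Grouping edges by direction splits the boundary of a convex polygon into $O(1/\eta)$ paths that are $10^{-5}\eta$-straight. We therefore want $\eta$ to be large, which makes the cuts more expensive. We can afford this because most arcs are flat.

For a dyadic interval $I\subseteq[0,L]$, let $\varepsilon_I$ be the maximum distance on $I$ between $\gamma$ and the affine map that agrees with $\gamma$ at the ends of $I$. The two endpoints of the arc $\gamma(I)$ form a witness set with error $\varepsilon_I$.

**Lemma 3.2.** *The sum of $\varepsilon_I$ over all arcs is at most $2\sqrt H\,L$.*

*Proof.* For $I=[a,b]$, put $D_I=|\gamma(b)-\gamma(a)|$ and
$$m_I=\left|\gamma\!\left(\tfrac{a+b}2\right)-\tfrac{\gamma(a)+\gamma(b)}2\right|.$$
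Let $I',I''$ be the halves of $I$. The parallelogram law gives
$$\frac{D_{I'}^2}{|I'|}+\frac{D_{I''}^2}{|I''|}=\frac{D_I^2}{|I|}+\frac{4m_I^2}{|I|}.$$
For every $j\ge0$, define $M_j^2=\sum m_I^2/|I|$ and $A_j^2=\sum\varepsilon_I^2/|I|$, where the sums run over the dyadic intervals of length $L2^{-j}$. Since $D_I\le|I|$, telescoping gives $\sum_jM_j^2\le L/4$.

We have $\varepsilon_I\le m_I+\max(\varepsilon_{I'},\varepsilon_{I''})$, and hence $A_j\le M_j+A_{j+1}/\sqrt2$. As $A_j\le\sqrt L$ for all $j$, iterating gives $A_j\le\sum_{i\ge0}2^{-i/2}M_{j+i}$. Therefore $\sum_jA_j^2\le16\sum_jM_j^2\le4L$.

By Cauchy–Schwarz, level $j$ contributes at most $\sqrt L\,A_j$ to the sum in the lemma. A second application, over the $H$ levels, finishes the proof. ∎

*Proof of Theorem 3.1.* Cut at every arc, with its endpoints as witnesses. By Lemma 3.2, this costs $O(\sqrt{\log n}+\eta\log n)\cdot\mathrm{OPT}$. Set $\eta=\sqrt{\log\log n/\log n}$. Lemma 2.3 with $m=O(1/\eta)$ then adds $O(\eta^{-1}\log\log n)\cdot\mathrm{OPT}$. ∎

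## 4 No constant factor for convex regions

Both lower bounds are proved for a stabbing problem. A *terrain* is a continuous piecewise linear function $f$ on $[0,1]$ with $f(0)=f(1)=0$. The *clearance* of a point $(x,y)$ is $y-f(x)$. A *post* of height $h$ at $x$ is the segment $\{x\}\times[f(x),f(x)+h]$.

Given convex regions above the terrain, let $\operatorname{stab}$ be the minimum total height of a set of posts that meets every region. For positive integers $\Lambda$ and $N$, we call such an instance *$(\Lambda,N)$-tame* if:

- $f$ is $\Lambda$-Lipschitz, and its breakpoints are multiples of $1/N$;
- every region $R$ lies in the strip $0<x<1$;
- every point of a region $R$ has clearance between $1/N$ and $\Lambda w(R)$, where $w(R)$ is the horizontal width of $R$.

A gap for stabbing does not directly give a gap for TSPN, since a tour must also travel along the terrain. We therefore superimpose many flattened copies at separate scales. Their stabbing costs add up, while their slopes cancel like the steps of a random walk.

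**Lemma 4.1** (From stabbing to tours). *Fix $\Lambda$ and a rational $a>0$. In time polynomial in its size and in $N$, a $(\Lambda,N)$-tame instance can be turned into a TSPN instance with the following properties.*

- *Its regions are affine images of the given regions, together with one segment.*
- *If $\operatorname{stab}\le a$, then $\mathrm{OPT}=O(1)$.*
- *In all cases, $\mathrm{OPT}=\Omega(\operatorname{stab}/a)$.*

*The constants in the last two items are absolute.*

*Proof.* Fix an integer $D\ge\max(2\Lambda^2/a^2,4\Lambda/a)$. Put $\mu=1/(aD)$, $M=8\Lambda N$ and $\ell_j=M^{1-j}$. Note that $\mu\Lambda\le1/4$.

We build terrains $F_0=0,F_1,\dots,F_D$. In layer $j$, divide $[0,1]$ into intervals of length $\ell_j$. The function $F_{j-1}$ is linear on each of them. An interval $[x_0,x_0+\ell_j]$ is *active* if the slope there is at most 1 in absolute value. For each active interval, apply the affine map
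$$(x,y)\mapsto\big(x_0+\ell_jx,\ F_{j-1}(x_0+\ell_jx)+\mu\ell_jy\big)$$
to the given instance. The image of the terrain defines $F_j$ on this interval, and the images of the regions join the TSPN instance. On inactive intervals, $F_j=F_{j-1}$. Finally, add the region $[-1,0]\times\{0\}$, and let $F$ be $F_D$ extended by zero.

The function $F$ is 2-Lipschitz. The derivatives $F_j'-F_{j-1}'$ are pairwise orthogonal, so $\int(F_j')^2\le D\mu^2\Lambda^2\le1/2$. Hence the active intervals of each layer have total length at least $1/2$.

Put $\kappa_j=\mu\ell_j/N$. Points of layer-$j$ regions have clearance at least $\kappa_j$ over $F_j$. Moreover,
$$|F-F_j|\le\sum_{i>j}\mu\Lambda\ell_i\le\kappa_j/4.$$
So over $F$, a point of a layer-$j$ region $R$ has clearance at least $3\kappa_j/4$, at most $2\mu\Lambda\ell_j$, and at most $w(R)/3$.

*Upper bound.* Suppose $\operatorname{stab}\le a$. Copy an optimal set of posts into every active interval, and move their feet to the graph of $F$. Each height grows by a factor of at most $5/4$, so the total is at most $\frac54D\mu a=\frac54$. Together with the graph of $F$, these posts give a tour of length $O(1)$.

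*From a tour to posts.* Let $T$ be a tour. The map $\Phi(x,y)=(x,y-F(x))$ is 3-Lipschitz, and $\Phi(T)$ meets the $x$-axis. Tile the upper half-plane by the squares $[id,(i+1)d]\times[d,2d]$, where $d$ ranges over the integer powers of two.

For each region $R$ in a layer, choose $p\in T\cap R$ and a square containing $\Phi(p)$. If a chosen square has side $d$, then $\Phi(T)$ has length at least $d/2$ in its $d/2$-neighborhood. These neighborhoods have bounded overlap, so the distinct chosen squares have total side $O(|T|)$. At the two $x$-coordinates bounding each chosen square, erect posts of height $7d$ on $F$.

These posts meet every region $R$. Indeed, $d\le w(R)/3$. The segment from $p$ to the farther horizontal extreme of $R$ has width at least $w(R)/2$ and slope at most 3 in absolute value. It therefore crosses one of the two vertical lines, at clearance at most $2d+3d+2d$.

*Lower bound.* For a post of height $h$, set $h_j=\min(h,2\mu\Lambda\ell_j)$ if $h\ge3\kappa_j/4$, and $h_j=0$ otherwise. Shortened to height $h_j$, the post meets the same layer-$j$ regions. If $h_j>0$, its top is then at most $2h_j$ above $F_j$. So the values $2h_j$ of the posts in an active interval sum to at least $\mu\ell_j\operatorname{stab}$.

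If $j$ is the first layer with $h_j>0$, the later layers contribute at most $\kappa_j/2\le h$. Thus $\sum_jh_j\le2h$. Summing over all active intervals, the total height of the posts is at least $D\mu\operatorname{stab}/8=\operatorname{stab}/(8a)$. ∎

We combine this with a theorem of Dinur, Guruswami, Khot and Regev [7], with vertex weights removed by duplicating vertices. For every $\varepsilon>0$ there is a $k$ such that, for a $k$-uniform hypergraph on $\nu$ vertices, it is NP-hard to distinguish between two cases:

- there is a vertex cover of size at most $\varepsilon\nu$;
- every set of at least $\nu/2$ vertices contains an edge.

**Theorem 4.2.** *For every constant $C$ there is a $k$ such that TSPN with convex $k$-gons is NP-hard to approximate within a factor of $C$.*

*Proof.* Let $q=2k$, and let $f$ interpolate $x^2-x$ linearly between the multiples of $1/q$. It has $q$ sides, and its slope increases by $2/q$ at each interior breakpoint. In the middle third of each side, place $\nu$ *sites* with spacing $1/(3q\nu)$, one for each vertex. Put $h=1/(q^2\nu)$.

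For each edge, and each assignment of its vertices to $k$ distinct sides, create a region. It is the convex hull of the points of clearance $h$ above the $k$ corresponding sites. This instance is $(2q,q^2\nu)$-tame.

Given a vertex cover of size at most $\varepsilon\nu$, erect posts of height $h$ at its sites on all sides. This shows $\operatorname{stab}\le\varepsilon/q$.

For the other case, let $p<p'$ be consecutive sites of a region. Between them, its lower boundary has clearance $h+g(x)$, where $g$ is the gap between $f$ and its chord over $[p,p']$. The breakpoint $y$ nearest to $(p+p')/2$ has distance at least $(p'-p)/6$ from both sites. For $p\le x\le y$, this breakpoint alone contributes $\frac2q\cdot\frac{(x-p)(p'-y)}{p'-p}$ to $g(x)$, and symmetrically for $x\ge y$. Hence
$$g(x)\ge\frac{\min(x-p,\,p'-x)}{3q}.$$

Say that a post of height $h'\ge h$ *covers* the sites within distance $3qh'$ of it. It covers at most $19h'/h$ sites. By the inequality above, any post meeting a region covers one of that region's sites.

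Suppose fewer than $q\nu/4$ sites are covered. Then at least $\nu/2$ vertices are each uncovered on more than $k$ sides. These vertices contain an edge, and we can assign its vertices to distinct sides on which they are uncovered. The corresponding region is missed. Therefore $\operatorname{stab}\ge1/(76q)$.

Lemma 4.1 with $a=\varepsilon/q$ now gives a gap of $\Omega(1/\varepsilon)$. ∎

## 5 No constant factor for segments

SSEH [22] states that for every $\eta>0$ there is a $\delta>0$ for which the following is NP-hard. Given a regular graph, decide whether some set with a $\delta$ fraction of the vertices has edge expansion at most $\eta$, or all such sets have expansion at least $1-\eta$.

**Theorem 5.1.** *Assuming SSEH, TSPN with segments is NP-hard to approximate within any constant factor.*

We will nest many families of segments with different slopes. Each segment passes low over many positions where a post could stand, and it can also be hit at its far end. In the positive case, one cheap set of posts serves all families. In the negative case, each family forces a small additional cost.

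We use SSEH only through a theorem of Manurangsi [16]. Assuming SSEH, for every $\delta_0>0$ and a bipartite graph with equal sides, it is NP-hard to distinguish between two cases. Either there is a biclique with a $\frac12-\delta_0$ fraction of each side, or there is none with a $\delta_0$ fraction of each side.

**Lemma 5.2.** *Assume SSEH, and fix positive integers $m,K$ and $0<\beta<1$. For a bipartite graph with equal sides $A,B$, it is NP-hard to distinguish between the following cases.*

- *(Yes) There are $X\subseteq A$ of density at most $2^{1-m}$ and $Y\subseteq B$ of density at least $2^{-1-m}$ such that all neighbors of $Y$ lie in $X$.*
- *(No) Any two subsets of $A^K$ and $B^K$ of density at least $\beta$ contain words that are adjacent in every coordinate.*

*Proof.* Take $\delta_0=\beta/(4mK)$, and pass to the bipartite complement of Manurangsi's graph. We output its $m$-th power, in which two tuples are adjacent if they are adjacent in every coordinate.

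In the positive case, the complement graph has a set $Y_0$ of density at least $\frac12-\delta_0$ whose neighbors lie in a set $X_0$ of density at most $\frac12+\delta_0$. Take $X=X_0^m$ and $Y=Y_0^m$.

In the negative case, we show by induction that in the $i$-th power, any two sets of density at least $i\delta_0$ on opposite sides span an edge. For $i=1$ this is the hypothesis. For $i>1$, in each set the first coordinates whose fibers have density at least $(i-1)\delta_0$ have density at least $\delta_0$. Choose an adjacent pair of such coordinates, and apply induction to their fibers. The case $i=mK$ gives the lemma. ∎

### The construction

Fix a power of two $b\ge2$. We build a tame instance with $\operatorname{stab}=O(\log b)$ in the Yes case and $\operatorname{stab}\ge b$ in the No case. Define the constants
$$\beta=2^{-200b},\quad\Delta=\frac\beta{16},\quad t=\frac b\Delta,\quad r=\frac{32}{\beta^2},\quad c=2\log_2b,\quad K=cr^t.$$
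Apply Lemma 5.2 with $2^m=r^t$. Put $\nu=|A|^K=|B|^K$ and $M=100\,t\,r^t\nu/\beta$.

**The terrain.** Take a complete $r$-ary tree of height $t$, and name its nodes $1,\dots,J$ in preorder. Leaves have *rank* 0 and the root has rank $t$. For a node $j$ of rank $i$, put $\theta_j=r^{i-t}$. Let $j^+$ be the first number after the subtree of $j$.

For $j\le J+1$, put $\ell_j=M^{1-j}$. A *$j$-interval* is an interval $[k\ell_j,(k+1)\ell_j)\subseteq[0,1)$ with $k$ an integer. The terrain is
$$f(x)=-\sum_{j\text{ not a leaf}}\theta_j\operatorname{dist}(x,\ell_j\mathbb Z).$$
The values $\theta_j$ of each rank sum to 1, so $f$ is $t$-Lipschitz.

**The marks.** For each leaf $j$, place *marks* at the multiples of $\ell_j/\nu$. Label them periodically by a de Bruijn cycle. This is a cyclic word of length $\nu$ over $A$ that contains every word of length $K$ exactly once.

**The segments.** Let $j$ be a node of rank $i\ge1$, let $I$ be a $j$-interval, and write $\theta=\theta_j$. The terms of $f$ from nodes before $j$ are linear on $I$. We subtract them, and scale both axes so that $I=[0,1)$. We measure all lengths in these units, and write $\lambda$ for the length of a $j^+$-interval. Then
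$$f(x)=-\theta\min(x,1-x)+F(x)+E(x),$$
where $F$ comes from the proper descendants of $j$ and $E$ from the later nodes. We have $-1/M\le F+E\le0$ and $-\lambda\le E\le0$.

A *landing point* is the midpoint $e$ of a $j^+$-interval in $[0.7,0.8)$. It is *good* if
$$|F(e)-F(x)|\le\theta(e-x)/3+2t\lambda\qquad\text{for all }x\in[0,e].$$

For each of the $r^i$ leaves below $j$, read the labels of its $K/r^i$ marks immediately to the left of $e$. Concatenating them gives a word $a(e)\in A^K$. The same definition applies to any point of $I$, with the marks continued periodically. Up to endpoints, the word is constant on each $j^+$-interval. Since $\nu$ divides $M$, the word of a uniformly random point of $I$ is uniform in $A^K$.

Put $\zeta=\theta\beta/\nu$, and note that $\zeta\ge100t/M$. To the words $z\in B^K$ we assign distinct *gates* $x_z\in[0.2,0.3]$, with spacing $\zeta/\theta$.

Whenever $e$ is good and $a(e)$ is adjacent to $z$ in every coordinate, we create a segment $s(e,z)$. It joins the point of clearance $\zeta$ above $x_z$ to the point of clearance $10t\lambda$ above $e$. We do this for all pairs $(j,I)$.

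The heights of the two endpoints differ by at most $0.1\theta+2\zeta$, and their horizontal distance is at least $0.4$. So $s(e,z)$ has slope at most $\theta/3$ in absolute value. Using that $e$ is good, its clearance $h(x)$ satisfies
$$6t\lambda+\theta(e-x)/3\le h(x)\le14t\lambda+2\theta(e-x)\qquad\text{for }\tfrac12\le x\le e,\tag{4}$$
$$\zeta/2+\theta(x-x_z)/2\le h(x)\le1\qquad\text{for }x_z\le x\le\tfrac12.\tag{5}$$
The instance is thus $(t,M^J)$-tame. It has polynomial size because $J$ is a constant.

### The analysis

**Lemma 5.3.** *For each pair $(j,I)$, the $j^+$-intervals whose landing point is not good have total length at most $\beta$.*

*Proof.* The derivatives of the terms of $F$ are orthogonal. Hence $\int_0^1(F')^2\le\theta^2\sum_{k\ge1}r^{-k}\le2\theta^2/r$.

Consider the points $y$ for which $\int_x^y|F'|>\theta(y-x)/3$ for some $x<y$. By F. Riesz's one-sided maximal inequality, they have measure at most
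$$\frac3\theta\int_0^1|F'|\le\frac5{\sqrt r}\le\beta.$$
Since $F$ is $t$-Lipschitz, a $j^+$-interval containing any other point has a good midpoint. ∎

**Lemma 5.4.** *In the Yes case, $\operatorname{stab}\le6c+16$.*

*Proof.* At each mark whose label lies in $X$, erect a post whose height is $3c$ times the spacing of that leaf's marks. There are $r^t$ leaves, and $X$ has density at most $2/r^t$. So these posts cost at most $6c$.

For each $(j,I)$, also erect a post of height $\zeta$ at every gate $x_z$ such that $z$ has no coordinate in $Y$. The fraction of such gates is at most $(1-1/(2r^t))^K\le e^{-c/2}\le1/b$. Posts at all gates would cost $\sum_j\theta_j\beta=t\beta=16b$, where the sum is over the non-leaf nodes. So these posts cost at most 16.

Consider a segment $s(e,z)$ for a node of rank $i$. If $z$ has no coordinate in $Y$, the segment is hit at its gate. Otherwise, some letter of $a(e)$ lies in $X$. Let $u$ be the spacing of the marks at the corresponding leaf. Then $u\ge M\lambda/\nu\ge100t\lambda$. The mark is within $Ku/r^i\le0.2$ of $e$. By (4), the clearance of the segment there is at most $14t\lambda+2cu\le3cu$, so the post at this mark hits it. ∎

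**Lemma 5.5.** *In the No case, $\operatorname{stab}\ge b$.*

*Proof.* Fix a set of posts that meets all segments. For a node $j$ and a $j$-interval $I$, consider the posts in $I$. Let $\operatorname{cost}(j,I)$ be the total length of their parts with clearance in $(\ell_{j^+},\ell_j]$. We prove by induction on the rank $i$ of $j$ that
$$\operatorname{cost}(j,I)\ge i\Delta\theta_j|I|.\tag{6}$$
For the root, this gives $t\Delta=b$. For leaves, there is nothing to prove.

Let $i\ge1$, and scale $I$ to $[0,1)$ as before. Let $j_1<\dots<j_r$ be the children of $j$, and put $j_{r+1}=j^+$. Let $X_0$ be the total length of the parts of posts in $I$ with clearance in $(\ell_{j_1},\ell_j]$. For a $j_s$-interval $Q\subseteq I$ with $1\le s\le r$, define its *excess*
$$X_{s,Q}=\operatorname{cost}(j_s,Q)-(i-1)\Delta\theta|Q|/r.$$
It is nonnegative by induction. We have
$$\operatorname{cost}(j,I)=(i-1)\Delta\theta+X_0+\sum_{s,Q}X_{s,Q}.$$
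Suppose for a contradiction that $X_0+\sum X_{s,Q}<\Delta\theta$. In particular, every post in $I$ has height less than $\ell_j$.

*Classes of posts.* A post in $I$ of height $h$ has class 0 if $h>2\ell_{j_1}$. It has class $s\in\{1,\dots,r\}$ if $2\ell_{j_{s+1}}<h\le2\ell_{j_s}$. By (4) and (5), posts without a class miss all segments of $(j,I)$. The posts of class 0 have total height at most $2X_0$. The posts of class $s\ge1$ in a $j_s$-interval $Q$ have total height at most $4\operatorname{cost}(j_s,Q)$.

*Half of the gates are unserved.* Say that a post at $x\le1/2$ *serves* $z$ if it meets some segment $s(e,z)$. By (5), its height $h$ is then at least $\zeta/2$, so it has class 0. Again by (5), it serves at most $1+2h/\zeta\le4h/\zeta$ words. In total, at most $8X_0/\zeta\le\nu/2$ words are served.

*Many landing points are unspoiled.* Say that a post of class $s\ge0$ and height $h$ at $x$ *spoils* the $j_{s+1}$-intervals that meet $[x,x+3h/\theta]$. Their total length is at most $4h/\theta$. By (4), if a post at $x\ge1/2$ meets $s(e,z)$, then it spoils the interval containing $e$.

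Let $U_s$ be the part of $[0.7,0.8)$ that is not spoiled by the classes $0,\dots,s$. It is a union of $j_{s+1}$-intervals, and $|U_0|\ge0.1-8X_0/\theta$.

For $s\ge1$, the posts of class $s$ in a $j_s$-interval $Q$ spoil a length of at most $16\operatorname{cost}(j_s,Q)/\theta$. We distinguish two cases.

- Suppose $\operatorname{cost}(j_s,Q)>2b\theta|Q|/r$. Then $X_{s,Q}$ is at least half of this cost, so the spoiled length is at most $32X_{s,Q}/\theta$.
- Otherwise, the spoiled length is at most $32b|Q|/r\le|Q|$. Everything spoiled lies in $Q$ and its right neighbor.

Each $j_s$-interval of $U_{s-1}$ is affected by at most two intervals of the second kind. Therefore
$$|U_s|\ge\Big(1-\frac{64b}r\Big)|U_{s-1}|-\frac{32}\theta\sum_QX_{s,Q}.$$
Iterating over $s=1,\dots,r$ gives
$$|U_r|\ge0.1\,e^{-128b}-32\Delta\ge8\beta.$$

*A segment is missed.* By Lemma 5.3, the intervals of $U_r$ with a good landing point have total length at least $7\beta$. The word of a random point of $I$ is uniform, so the words $a(e)$ of these landing points have density at least $7\beta$ in $A^K$. The unserved words have density at least $1/2$ in $B^K$.

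By the No case of Lemma 5.2, one of these words $a(e)$ is adjacent to an unserved word $z$ in every coordinate. So the segment $s(e,z)$ belongs to the instance. No post at $x\le1/2$ meets it, since $z$ is unserved. No post at $x\ge1/2$ meets it, since $e\in U_r$. This contradiction proves (6). ∎

*Proof of Theorem 5.1.* Apply Lemma 4.1 with $a=6c+16=O(\log b)$. All regions of the resulting instance are segments. By Lemmas 5.4 and 5.5, its optimum is $O(1)$ in the Yes case and $\Omega(b/\log b)$ in the No case. The constant $b$ can be arbitrarily large. ∎

## References

1. E. Ackerman, B. Keszegh, D. Pálvölgyi. Coloring hypergraphs defined by stabbed pseudo-disks and ABAB-free hypergraphs. *SIAM J. Discrete Math.*, 2020.
2. E. Arkin, R. Hassin. Approximation algorithms for the geometric covering salesman problem. *Discrete Appl. Math.*, 1994.
3. S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. *J. ACM*, 1998.
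4. S. Bandyapadhyay, K. Clinch, W. Lochet, D. Lokshtanov, S. Saurabh, J. Xue. PTASes for Euclidean TSP with unit disk and unit square neighborhoods. *SODA*, 2025.
5. M. de Berg, J. Gudmundsson, M. Katz, C. Levcopoulos, M. Overmars, A. F. van der Stappen. TSP with neighborhoods of varying size. *J. Algorithms*, 2005.
6. T. M. Chan, E. Grant, J. Könemann, M. Sharpe. Weighted capacitated, priority, and geometric set cover via improved quasi-uniform sampling. *SODA*, 2012.
7. I. Dinur, V. Guruswami, S. Khot, O. Regev. A new multilayered PCP and the hardness of hypergraph vertex cover. *SIAM J. Comput.*, 2005.
8. R. Dudley. Metric entropy of some classes of sets with differentiable boundaries. *J. Approx. Theory*, 1974.
9. A. Dumitrescu, J. Mitchell. Approximation algorithms for TSP with neighborhoods in the plane. *J. Algorithms*, 2003.
10. A. Dumitrescu, C. Tóth. Constant-factor approximation for TSP with disks. arXiv:1506.07903, 2015.
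11. F. Eisenbrand, M. Gallato, O. Svensson, M. Venzin. A QPTAS for stabbing rectangles. arXiv:2107.06571, 2021.
12. K. Elbassioni, A. Fishkin, R. Sitters. Approximation algorithms for the Euclidean traveling salesman problem with discrete and continuous neighborhoods. *Int. J. Comput. Geom. Appl.*, 2009.
13. D. Gaur, T. Ibaraki, R. Krishnamurti. Constant ratio approximation algorithms for the rectangle stabbing problem and the rectilinear partitioning problem. *J. Algorithms*, 2002.
14. B. Ghaseminia, M. Salavatipour. A PTAS for travelling salesman problem with neighbourhoods over parallel line segments of similar length. arXiv:2504.02190, 2025.
15. P. Jones. Rectifiable sets and the traveling salesman problem. *Invent. Math.*, 1990.
16. P. Manurangsi. Inapproximability of maximum biclique problems, minimum $k$-cut and densest at-least-$k$-subgraph from the small set expansion hypothesis. *Algorithms*, 2018.
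17. C. Mata, J. Mitchell. Approximation algorithms for geometric tour and network design problems. *SoCG*, 1995.
18. J. Mitchell. Guillotine subdivisions approximate polygonal subdivisions. *SIAM J. Comput.*, 1999.
19. J. Mitchell. A PTAS for TSP with neighborhoods among fat regions in the plane. *SODA*, 2007.
20. J. Mitchell. A constant-factor approximation algorithm for TSP with pairwise-disjoint connected neighborhoods in the plane. *SoCG*, 2010.
21. J. Pach, G. Tardos, G. Tóth. Indecomposable coverings. *Canad. Math. Bull.*, 2009.
22. P. Raghavendra, D. Steurer. Graph expansion and the unique games conjecture. *STOC*, 2010.
23. S. Safra, O. Schwartz. On the complexity of approximating TSP with neighborhoods and related problems. *Comput. Complexity*, 2006.
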